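\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gr}{\mathrm{Gr}^{top}}

\begin{document}

\title{$p$-adic Abel-Jacobi map and algebraic cycles for the fifth symmetric power of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every elliptic curve $E$ over an algebraically closed field of characteristic zero, we construct null-homologous $2$-cycles on $E^5$ which span an infinite-dimensional subspace of the Griffiths group of $\Sym^5h^1(E)$. Over $\overline{\Q}$, this confirms a prediction of the Beilinson-Bloch conjecture.

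The cycles come from a correspondence between $E^3$ and the fibre square of a non-isotrivial elliptic surface. Their independence follows from a theorem on the $p$-adic Abel-Jacobi images of graphs of isogenies, which holds in every dimension and requires neither complex multiplication nor a congruence subgroup.
\end{abstract}

\section{\textbf{Introduction}}

This article is concerned with algebraic cycles for the odd symmetric powers of an elliptic curve $E$. Over a number field, the conjecture of Beilinson and Bloch \cite{Bloch} equates the order of vanishing of $L(\Sym^{2n+1}E,s)$ at $s=n+1$ with the rank of the group of null-homologous $n$-cycles of the motive $\Sym^{2n+1}h^1(E)$. For $n=0$ these cycles are points, and for $n=1$ some are supplied by the Ceresa cycles of curves of genus three. We treat the next case, $n=2$. If $E/\Q$ has no complex multiplication, the quadratic twists of $L(\Sym^5E,s)$ are entire \cite{NT} and infinitely many of them have sign $-1$, so the conjecture predicts infinite rank over $\overline{\Q}$. To our knowledge, not even one cycle of infinite order was known for such a curve. We prove that the rank is infinite for every $E$, even modulo algebraic equivalence.

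The statements require some notation. Let $k$ be an algebraically closed field of characteristic zero. All Chow groups have rational coefficients. For $X$ smooth and projective of dimension $2n+1$, with $n\geq1$, let $CH_n(X)_0$ be the group of null-homologous $n$-cycles. Let $\mathcal N(X)$ be its subspace spanned by the images, under correspondences, of null-homologous cycles of dimension $r<n$ on arbitrary smooth projective varieties. This is a step of Nori's filtration \cite{Nori2}. We put
\[
\Gr(X)=CH_n(X)_0/\mathcal N(X).
\]
The case $r=0$ gives the algebraically trivial cycles, so $\Gr(X)$ is a quotient of the Griffiths group. For $X=E^5$, the case $r=1$ also removes all cycles which are obtained from a Ceresa cycle by a correspondence.

The group $G_n=\{\pm1\}^n\rtimes\Sigma_n$ acts on the $n$-th power of an elliptic curve $A$. An invariant differential $\eta\neq0$ of $A$ gives a form $\eta^n$ of top degree on $A^n$, on which $G_n$ acts by a character $\chi$. The Scholl projector
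\[
\epsilon=\epsilon_n=\frac1{|G_n|}\sum_{\gamma\in G_n}\chi(\gamma)\gamma
\]
satisfies $\epsilon H^*(A^n)=\Sym^nH^1(A)$ (\cite{BDP}, lemma 1.8). It cuts out the motive $\Sym^nh^1(A)$.

\begin{theorem}\label{main}
Let $E$ and $A$ be any elliptic curves over $k$.

a) The space $\Gr(E^3\times A^2)$ has infinite dimension.

b) The space $\epsilon_5\Gr(E^5)$ has infinite dimension. In particular, the Griffiths group of $\Sym^5h^1(E)$ has infinite rank.
\end{theorem}

The cycles are first constructed on other varieties. Write $Y=Y_1(5)$ for the open modular curve, which is a fine moduli space. Let $\varpi:S\to X_1(5)$ be any finite morphism from a smooth connected projective curve, and let $S^\circ=\varpi^{-1}(Y)$. We denote by $\cE$ both the universal elliptic curve over $Y$ and its pullback to $S^\circ$. Every non-isotrivial family of elliptic curves takes this form after a finite base change. By a \emph{Kuga-Sato variety} of dimension $n+1$ we mean a smooth projective compactification $\pi:W\to S$ of the fibred power $\cE^n\to S^\circ$, with $\pi^{-1}(S^\circ)=\cE^n$.

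An isogeny $\varphi:A\to\cE_t$, with $t\in S^\circ(k)$, induces a morphism $\iota_\varphi:A^n\to\cE_t^n\subset W$. Its \emph{isogeny cycle} is
\begin{equation}\label{cycle}
\Delta_\varphi=\frac1{|G_n|}\sum_{\gamma\in G_n}\chi(\gamma)\,\mathrm{Graph}(\iota_\varphi\circ\gamma)\ \in CH_n(W\times A^n)_0 .
\end{equation}
For $S$ a modular curve and $A$ with complex multiplication, these are essentially the generalized Heegner cycles of \cite{BDP}.

\begin{theorem}\label{isog}
Let $n\geq1$, let $W$ be a Kuga-Sato variety and $V$ a smooth projective variety, both of dimension $n+1$, and let $\Gamma\in CH^{n+1}(W\times V)$. Assume that $\Gamma^*\Omega\neq0$ for some $\Omega\in H^0(V,\Omega_V^{n+1})$. Then, for every elliptic curve $A$ over $k$, the cycles $(\Gamma\times id)_*\Delta_\varphi$ span an infinite-dimensional subspace of $\Gr(V\times A^n)$.
\end{theorem}

One may take $V=W$ whenever $W$ has a nonzero regular form of top degree. The next theorem, proved in section 2, allows us to take $V=E^3$.

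\begin{theorem}\label{corr}
For every elliptic curve $E$ over $k$, there are a Kuga-Sato threefold $W$ and a correspondence $\Gamma\in CH^3(W\times E^3)$ such that $\Gamma^*$ is nonzero on $H^0(E^3,\Omega^3)$.
\end{theorem}

In section 3 we express the $p$-adic Abel-Jacobi image of $\Delta_\varphi$ as a cup product on the fibre over $t$. In section 4 we show that it varies analytically with $t$, and we compute its derivative. In section 5 we deduce that its values lie in no finite extension of $\Q_p$, and we prove theorems \ref{isog} and \ref{main}.

For the third power, cycles on $E^3$ were studied by Bloch \cite{Bloch} and by Buhler, Schoen and Top \cite{BST}. Shnidman and Sweeting \cite{SS} have recently proved that the Griffiths group of $E^3_{\overline\Q}$ has infinite rank for a density one set of Legendre curves over $\Q$. In dimension five, Fakhruddin \cite{Fak} proved infinite generation for the generic abelian variety, with cycles in the kernel of the Abel-Jacobi map. The closest result to theorem \ref{main} is that of Collino, Naranjo and Pirola \cite{CNP}: the Fano surface of a general cubic threefold has a non-torsion Abel-Jacobi invariant in the primitive fifth cohomology of the intermediate Jacobian. Our cycles are relatives of theirs, since equation (\ref{cubic}) below describes lines on cubic threefolds with an action of the alternating group $A_4$ (cf. \cite{Hart}). Their theorem, being about a general cubic, does not decide the case of any given elliptic curve, and we do not use it.

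For $V=W$ over a modular or Shimura curve, and $A$ with complex multiplication, infinite generation of the Griffiths group was proved, under Heegner hypotheses, by Burungale \cite{Bur} and by Bertolini, Darmon, Lilienfeldt and Prasanna \cite{BDLP}; see also \cite{Lil}. The use of Galois conjugation to prove infinite generation goes back to Schoen \cite{Schoen} and Nori \cite{Nori1}. The reduction in lemma \ref{formula} of a $p$-adic Abel-Jacobi image to a cup product on a subvariety follows Darmon and Rotger \cite{DR}, and Blanco-Chac\'on and Sols \cite{BS}, who treat the graph of a curve in a Hilbert modular surface.

\bigskip

We close the introduction with the reason why $\Delta_\varphi$ is null-homologous. We may suppose $k=\mathbb C$. The restriction of $H^*(W)$ to a fibre $W_t=\cE_t^n$ consists of classes invariant under monodromy. The monodromy group has finite index in $SL_2(\mathbb Z)$, so it has no nonzero invariants in $\Sym^nH^1(\cE_t)$. Hence
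\begin{equation}\label{null}
\epsilon\left(H^*(W)|_{W_t}\right)=0 .
\end{equation}
By the K\"unneth formula and Poincar\'e duality, the class of $\Delta_\varphi$ is the linear map $\epsilon\circ\iota_\varphi^*:H^*(W)\to H^*(A^n)$. As $\epsilon$ commutes with $\varphi^*$, this map vanishes by (\ref{null}).

\section{\textbf{Kuga-Sato threefolds and the cube of an elliptic curve}}

\subsection{A pencil of quadratic forms}

Fix a primitive cube root of unity $\zeta$. Any elliptic curve $E$ is a double cover of the line branched at the cube roots of unity and at a fourth point $a$. If $a=0$ or $a=\infty$, then $j(E)=0$. We assume for the moment that $j(E)\neq0$, so that $s=a^3$ belongs to $k\setminus\{0,1\}$. Put
\[
g(w)=w^3-1,\qquad \ell_i(w)=w-\zeta^ia\quad(i=1,2,3),
\]
and consider on $k^3$ the pencil of bilinear forms
\[
Q_w(\xi,\xi')=\sum_{j=1}^3(w-\zeta^j)\,\xi^{(j)}\xi'^{(j)} .
\]
Let $E_i^\circ\subset\mathbb A^3$ be the curve of those $\xi$ for which $Q_w(\xi,\xi)=\ell_i(w)$ identically in $w$. Its closure $E_i\subset\mathbb P^3$ is the base locus of a pencil of quadrics whose four singular members lie at the distinct roots of $g\ell_i$. So $E_i$ is a smooth curve of genus one, contained in no plane, and isomorphic to the double cover of the line branched at these roots. The substitution $w\mapsto\zeta^iw$ shows that $E_i\approx E$.

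Let $F$ be the function field of $E_1\times E_2\times E_3$, and let $(\xi_1,\xi_2,\xi_3)$ be the generic point. We define $\mu\in F$ and three linear polynomials in $F[w]$ by
\[
\mu=\det(\xi_1,\xi_2,\xi_3),\quad x=Q_w(\xi_2,\xi_3),\quad y=Q_w(\xi_1,\xi_3),\quad z=Q_w(\xi_1,\xi_2).
\]
Write $x=x_0+x_1w$.

\begin{lemma}\label{indep}
The functions $x_0,x_1,\mu$ are algebraically independent over $k$. The root $w_0$ of $z$ is transcendental over $k$, and $y(w_0)\neq0$.
\end{lemma}

\textbf{Proof:} Let $\nu=\xi_2\times\xi_3$ be the vector product. By the Cauchy-Binet formula,
\[
\ell_2\ell_3-x^2=\sum_j(\nu^{(j)})^2\prod_{m\neq j}(w-\zeta^m).
\]
Hence $x$ determines $\nu$ up to the signs of its coordinates. On the dense open set where $\nu\neq0$, the plane orthogonal to $\nu$ meets $E_2^\circ$ and $E_3^\circ$ in finite sets. So the map $(x_0,x_1):E_2^\circ\times E_3^\circ\to\mathbb A^2$ is generically finite, and thus dominant. Since $E_1$ lies in no plane, $\mu=\xi_1\cdot\nu$ is a nonconstant function of $\xi_1$. This proves the first assertion.

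By symmetry, the two coefficients of $z$ are algebraically independent, so $w_0$ is transcendental. The coordinates of $\xi_1$ are nonzero, so the linear form $Q_{w_0}(\xi_1,\cdot)$ is nonzero. It depends only on $(\xi_1,\xi_2)$, and therefore does not vanish at the generic point of $E_3$. $\square$

\subsection{A family of curves of genus two}

The Gram determinant of $\xi_1,\xi_2,\xi_3$ for $Q_w$ equals $\mu^2g$. Expanding it, we obtain
\begin{equation}\label{cubic}
\ell_1x^2+\ell_2y^2+\ell_3z^2-2xyz=f,
\end{equation}
where
\[
f=\ell_1\ell_2\ell_3-\mu^2g=\alpha w^3-\beta,\qquad \alpha=1-\mu^2,\quad\beta=s-\mu^2 .
\]
Since $\alpha-\beta=1-s\neq0$, the equation
\[
C:\quad v^2=-f(w)g(w)
\]
defines a curve of genus two over $k(\mu)$, with the rational point $o=(1,0)$. Let $J$ be its Jacobian. For $j=0,1$, let $\delta_j$ be the invariant differential of $J$ which corresponds to $w^jdw/v$. Let $\cJ$ be a smooth projective threefold over $k$ having the same function field as $J$.

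\begin{proposition}\label{dominant}
There is a dominant rational map $\psi:E^3\dashrightarrow\cJ$.
\end{proposition}

\textbf{Proof:} Consider the polynomial
\[
h=f-\ell_1x^2=\ell_2y^2+\ell_3z^2-2xyz .
\]
Its coefficients lie in the polynomial ring $k[x_0,x_1,\mu]$. Specializing to $x=0$ shows that $h$ is a separable cubic, prime to $g$. It is prime to $f$, because $\ell_1$ and $x$ are. It is prime to $z$, because $h(w_0)=\ell_2(w_0)y(w_0)^2\neq0$ by lemma \ref{indep}.

Let $w_1,w_2,w_3\in\overline F$ be the roots of $h$, and let $r_i$ be the value of $(\ell_2y-xz)/z$ at $w_i$. The identity
\[
(\ell_2y-xz)^2-(x^2-\ell_2\ell_3)z^2=\ell_2h
\]
shows that the three points $(w_i,r_i)$ lie on the conic
\begin{equation}\label{conic}
r^2=x(w)^2-\ell_2(w)\ell_3(w).
\end{equation}
This conic is smooth, as is again seen at $x=0$.

At $w=w_i$ we have $f=\ell_1x^2$ and $-\mu^2g=f-\ell_1\ell_2\ell_3=\ell_1r_i^2$. Therefore $r_i\neq0$, and
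\[
v_i=\mu^{-1}\ell_1(w_i)x(w_i)r_i
\]
satisfies $v_i^2=-f(w_i)g(w_i)\neq0$. The divisor $\sum_i(w_i,v_i)-3o$ of $C$ is defined over $F$. Its class is a point of $J(F)$, and we call it $\psi$.

To prove dominance it is enough to show that $\psi^*(\delta_0\wedge\delta_1)$ is nonzero as a differential relative to $k(\mu)$. Differentiating $h(w_i)=0$ gives
\[
h'(w_i)\,dw_i=2\ell_1(w_i)x(w_i)(dx_0+w_i\,dx_1).
\]
With $c_i=1/(h'(w_i)r_i)$, it follows that
\[
\psi^*\delta_j=\sum_i\frac{w_i^j\,dw_i}{v_i}=2\mu\sum_ic_iw_i^j(dx_0+w_i\,dx_1).
\]
Let $h_3$ be the leading coefficient of $h$. For $\{i,j,m\}=\{1,2,3\}$ we have $h'(w_i)h'(w_j)=-h_3(w_i-w_j)^2h'(w_m)$. Hence
\begin{align*}
\psi^*(\delta_0\wedge\delta_1)&=4\mu^2\sum_{i<j}c_ic_j(w_i-w_j)^2\,dx_0\wedge dx_1\\
&=-\frac{4\mu^2}{h_3r_1r_2r_3}\left(\sum_m\frac{r_m}{h'(w_m)}\right)dx_0\wedge dx_1 .
\end{align*}
By Lagrange interpolation, the last sum vanishes only if the three distinct points $(w_m,r_m)$ are collinear. This cannot happen on the smooth conic (\ref{conic}). Finally, $dx_0\wedge dx_1\neq0$ by lemma \ref{indep}. $\square$

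\begin{lemma}\label{regular}
The rational form $\omega_\cJ=d\mu\wedge\delta_0\wedge\delta_1$ is regular on $\cJ$.
\end{lemma}

\textbf{Proof:} We may suppose $k=\mathbb C$. A rational form of top degree on a smooth projective variety is regular if it is square integrable. Under the generically finite map $C\times C\to J$, our form pulls back to
\[
(w_2-w_1)\,\frac{d\mu\wedge dw_1\wedge dw_2}{v_1v_2},
\]
where now $(w_1,v_1)$ and $(w_2,v_2)$ are the coordinates on the two factors. As $|w_2-w_1|^2\leq2|w_1|^2+2|w_2|^2$, it suffices to show that $I_0I_1$ is integrable over the $\mu$-plane, where
\[
I_j(\mu)=\int_{\mathbb C}\frac{|w|^{2j}\,d^2w}{|w^3-1|\,|\alpha w^3-\beta|}.
\]
Both functions are finite and continuous where $\alpha\beta\neq0$.

The zeros of $\beta$ are simple because $s\neq0$, and $\alpha$ does not vanish at them. Near such a zero, the region $|w|\geq1/2$ makes a bounded contribution. In the region $|w|\leq1/2$ we substitute $w=\beta^{1/3}w'$, and find $I_0=O(|\beta|^{-1/3})$ and $I_1=O(1)$. The substitution $w\mapsto1/w$ exchanges $I_0$ with $I_1$ and $\alpha$ with $\beta$, which takes care of the zeros of $\alpha$.

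When $\mu\to\infty$, each root of $f$ approaches a root of $g$, at a distance comparable to $|\mu|^{-2}$. Hence $I_j=O(|\mu|^{-2}\log|\mu|)$. In all three cases $I_0I_1$ is integrable. $\square$

\subsection{The correspondence}

\textbf{Proof of theorem \ref{corr}:} Composing $\Gamma$ with the graph of an isogeny, we may replace $E$ by an isogenous curve. So we assume $j(E)\neq0$.

Put $\tau=\beta/\alpha$ and $b=\tau^{1/2}+\tau^{-1/2}$, which are transcendental over $k$. Over a finite extension of $k(\mu)$, a rescaling of $w$ and $v$ brings $C$ to the form $v^2=w^6-bw^3+1$. The functions $w'=w+w^{-1}$ and $v'=v(w+1)/w^2$ define a morphism from $C$ to the elliptic curve
\[
B:\quad v'^2=(w'+2)(w'^3-3w'-b).
\]
It pulls $dw'/v'$ back to $(w-1)dw/v$. Composing with $w\mapsto\zeta w$ gives a second morphism, with pullback $(\zeta^2w-\zeta)dw/v$. These two forms are independent, so $J$ is isogenous to $B\times B$. At $b=2$ the quartic is $(w'+2)(w'-2)(w'+1)^2$. Thus $j(B)$, as a function of $b$, has a pole and is not constant.

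Choose a finite extension $k(S)$ of $k(\mu)$ over which $B$, a point of order $5$ of $B$, and an isogeny $B\times B\to J$ are all defined. We obtain a finite morphism $S\to X_1(5)$, a Kuga-Sato threefold $W$, and a dominant rational map $\rho:W\dashrightarrow\cJ$.

A compositum of the function fields of $W$ and $E^3$ over that of $\cJ$ provides a smooth projective threefold $Z$, with generically finite morphisms $q_1:Z\to W$ and $q_2:Z\to E^3$ such that $\rho q_1=\psi q_2$. Let $\Gamma=(q_1,q_2)_*[Z]$. By proposition \ref{dominant} and lemma \ref{regular}, $\Omega=\psi^*\omega_\cJ$ is a nonzero regular form on $E^3$, and
\[
\Gamma^*\Omega=q_{1*}q_2^*\psi^*\omega_\cJ=q_{1*}q_1^*\rho^*\omega_\cJ=\deg(q_1)\,\rho^*\omega_\cJ\neq0.\qquad\square
\]

\section{\textbf{The $p$-adic Abel-Jacobi map}}

\subsection{Evaluation on forms of top degree}

Let $L\subset\Qpb$ be a finite extension of $\Q_p$, possibly ramified. Let $X$ be the generic fibre of a smooth projective $\cO_L$-scheme of relative dimension $2n+1$. The representation $M=H^{2n+1}_{et}(X_{\Qpb},\Q_p(n+1))$ is crystalline of weight $-1$ \cite{KM}. Hence the exponential map of Bloch and Kato \cite{BK} is an isomorphism
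\[
\exp:H^{2n+1}_{dR}(X/L)/\Fil^{n+1}\longrightarrow H^1_f(L,M).
\]
The \'etale Abel-Jacobi map takes values in $H^1_f(L,M)$ (\cite{Nek}, theorem 3.1). Composing it with $\exp^{-1}$, using Poincar\'e duality, and letting $L$ grow, we get
\[
AJ_p:CH_n(X_{\Qpb})_0\longrightarrow\left(\Fil^{n+1}H^{2n+1}_{dR}(X_{\Qpb})\right)^\vee .
\]
This map is Galois equivariant and compatible with correspondences between the generic fibres.

\begin{lemma}\label{kills}
For $\theta\in H^0(X,\Omega^{2n+1})$, the map $z\mapsto AJ_p(z)(\theta)$ vanishes on $\mathcal N(X_{\Qpb})$.
\end{lemma}

\textbf{Proof:} Let $z$ be the image under a correspondence of a null-homologous $r$-cycle, with $r<n$, on a variety $T$ of dimension $d$. Enlarge $L$ so that all these are defined over it. The \'etale class of $z$ comes from a class $c\in H^1(L,M')$, where $M'\subseteq M$ is the image of $H^{2d-2r-1}_{et}(T_{\Qpb},\Q_p(d-r))$.

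The extension defined by $c$ is a subrepresentation of the crystalline extension defined by $z$, so $c\in H^1_f(L,M')$. Since $M'$ also has weight $-1$, we get $c\in\exp D_{dR}(M')$. Thus $AJ_p(z)$ is represented by an element of $D_{dR}(M')$.

The Hodge filtration of $H^{2d-2r-1}_{dR}(T)(d-r)$ has all its jumps in degrees $\geq-r-1$. By the de Rham comparison theorem,
\[
D_{dR}(M')\subseteq\Fil^{-r-1}D_{dR}(M)=\Fil^{n-r}H^{2n+1}_{dR}(X)\subseteq\Fil^1H^{2n+1}_{dR}(X).
\]
The last space is orthogonal to $\theta\in\Fil^{2n+1}$. $\square$

\subsection{Finite polynomial cohomology}

We recall what we need from Besser \cite{Be1}. A sign $\pm$ will always depend on $n$ alone.

Let $\mathcal X$ be smooth and projective over $\cO_L$, with generic fibre $X$. Let $\kappa$ be the residue field of $L$, and $\Phi$ the $L$-linear Frobenius on rigid cohomology. Consider rational polynomials $P$ with $P(0)=1$ whose roots have complex absolute value $|\kappa|^{i/2}$. The group $H^i_P(\mathcal X,m)$ is the cohomology in degree $i$ of the mapping fibre of
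\[
P(\Phi):\Fil^mR\Gamma_{dR}(X)\longrightarrow R\Gamma_{rig}(\mathcal X_\kappa/L),
\]
formed with the functorial complexes of \cite{Be2}. The limit of these groups over $P$ is $H^i_{fp}(\mathcal X,m)$. By \cite{Be1}, section 2, there is a functorial exact sequence
\begin{equation}\label{besser}
0\to H^{i-1}_{dR}(X)/\Fil^m\overset{\mathbf i}{\longrightarrow}H^i_{fp}(\mathcal X,m)\overset{\mathbf p}{\longrightarrow}\Fil^mH^i_{dR}(X)\to0,
\end{equation}
where $\mathbf i(c)$ is represented by $(0,P(\Phi)c)$. There are also cup products, compatible with $\mathbf p$, such that $\mathbf i(c)\cup c'=\mathbf i(c\cup\mathbf p(c'))$. In relative dimension $d$, the trace on $H^{2d+1}_{fp}(\mathcal X,d+1)$ is $\mathbf i^{-1}$ followed by the de Rham trace.

Suppose now that $\mathcal X$ has relative dimension $2n+1$. Let $\sum a_j\mathcal Z_j$ be a null-homologous cycle whose components are smooth and proper of relative dimension $n$ over $\cO_L$. Theorem 1.2 of \cite{Be1}, together with the comparison between syntomic and \'etale classes in \cite{Be2}, section 9, states that
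\begin{equation}\label{integral}
AJ_p\Big(\sum a_j\mathcal Z_j\Big)(\theta)=\pm\sum a_j\,tr_{\mathcal Z_j}\big(\widetilde\theta|_{\mathcal Z_j}\big)
\end{equation}
for every $\theta\in\Fil^{n+1}H^{2n+1}_{dR}(X)$ and every lift $\widetilde\theta\in H^{2n+1}_{fp}(\mathcal X,n+1)$.

\subsection{Application to isogeny cycles}\label{setting}

From here until the end of the proof of proposition \ref{padic}, we fix a prime $p>5$ and a finite extension $K$ of $\Q_p$, and we assume the following.

$\bullet$ The morphisms $W\to S\to X_1(5)$ extend to morphisms of smooth projective $\cO_K$-schemes $\cW\to\mathcal S\to X_1(5)$.

$\bullet$ Over the preimage $\mathcal S^\circ$ of $Y$, the scheme $\cW$ is the abelian scheme $\cE^n$.

$\bullet$ The curve $A$ and its differential $\eta$ are defined over $K$, and $A$ extends to an elliptic curve $\mathcal A$ over $\cO_K$.

$\bullet$ A nonzero form $\omega\in H^0(W,\Omega^{n+1})$ is given over $K$.

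The numbers to be studied are
\[
I(\varphi)=AJ_p(\Delta_\varphi)(\omega\otimes\eta^n)\in\Qpb ,
\]
for $t\in S^\circ(\Qpb)$ and $\varphi:A\to\cE_t$ an isogeny. Galois equivariance gives
\begin{equation}\label{galois}
I(\sigma\varphi)=\sigma I(\varphi)\qquad\text{for }\sigma\in\mathrm{Gal}(\Qpb/K).
\end{equation}
If $t$ and $\varphi$ are defined over a finite extension $L$ of $K$, then $\cE_t$ has good reduction, so that $t\in\mathcal S^\circ(\cO_L)$.

We write $\cL=\Sym^n\mathcal H^1_{dR}(\cE)$, both on $Y$ and on $S^\circ$. It carries the Gauss-Manin connection $\nabla$, the Hodge filtration, and the Poincar\'e pairing $\langle\ ,\ \rangle$. The restriction of $\omega$ to $\cE^n$ is fixed by $\epsilon$, and we view it also as a section of $\Fil^n\cL\otimes\Omega^1_{S^\circ}$.

Work over a finite extension $L$ of $K$, and choose a lift $\widetilde\omega\in H^{n+1}_{fp}(\cW,n+1)$ of $\omega$. For $t\in\mathcal S^\circ(\cO_L)$ the fibre $W_t$ has dimension $n$, so (\ref{besser}) gives an isomorphism $\mathbf i:H^n_{dR}(W_t)\approx H^{n+1}_{fp}(\cW_t,n+1)$. Define
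\[
\varrho(t)=\epsilon\,\mathbf i^{-1}(\widetilde\omega|_{\cW_t})\in\cL_t .
\]
By (\ref{null}), it does not depend on the lift.

\begin{lemma}\label{formula}
If $\varphi:A\to\cE_t$ is defined over $L$, then $I(\varphi)=\pm\langle\varphi^*\varrho(t),\eta^n\rangle$.
\end{lemma}

\textbf{Proof:} Lift $\eta^n$ to $\widetilde\eta\in H^n_{fp}(\mathcal A^n,0)$. The external product of $\widetilde\omega$ and $\widetilde\eta$ lifts $\omega\otimes\eta^n$. The isogeny extends over $\cO_L$, so each graph in (\ref{cycle}) extends to a closed subscheme of $\cW\times\mathcal A^n$ isomorphic to $\mathcal A^n$. Put $c=\mathbf i^{-1}(\widetilde\omega|_{\cW_t})$. On the graph of $\iota_\varphi\circ\gamma$, the external product restricts to
\[
\mathbf i(\gamma^*\varphi^*c)\cup\widetilde\eta=\mathbf i(\gamma^*\varphi^*c\cup\eta^n),
\]
whose trace is $\langle\gamma^*\varphi^*c,\eta^n\rangle$. Now apply (\ref{integral}). $\square$

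\section{\textbf{Differentiation of the $p$-adic Abel-Jacobi map}}

\subsection{Primitives on residue discs}

For a modular curve, the following proposition corresponds to the description of $AJ_p$ by Coleman primitives in \cite{BDP}.

\begin{proposition}\label{primitive}
Let $D$ be the residue disc of a point of $\mathcal S^\circ(\cO_L)$. There is a rigid analytic section $\varrho_D$ of $\cL$ on $D$ such that $\nabla\varrho_D=\pm\omega$ and $\varrho_D(t)=\varrho(t)$ for all $t\in D(L)$.
\end{proposition}

\textbf{Proof:} Let $W_0$ be the fibre of $\cW_\kappa$ over the reduction of $D$. Its tube is $\cT=\pi^{-1}(D)$. Since $W_0$ is proper, there is a canonical quasi-isomorphism $R\Gamma(\cT,\Omega^\bullet)\to R\Gamma_{rig}(W_0/L)$. For any polynomial $P$, let $H_P(\cT)$ be the cohomology in degree $n+1$ of the mapping fibre of the composition
\[
R\Gamma(\cT,\Omega^{n+1})[-n-1]\to R\Gamma(\cT,\Omega^\bullet)\to R\Gamma_{rig}(W_0/L)\overset{P(\Phi)}{\longrightarrow}R\Gamma_{rig}(W_0/L).
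\]
For $P=1$ this is $H^n(\cT,\Omega^{\leq n})$, where $\Omega^{\leq n}$ is the quotient of $\Omega^\bullet_\cT$ by its last term.

Choose $P$ such that $\widetilde\omega$ comes from $H^{n+1}_P(\cW,n+1)$, and let $t\in D(L)$. The complexes are functorial for the inclusions $W_t\subset\cT\subset W^{rig}$, so restriction to $\cW_t$ factors as
\[
H^{n+1}_P(\cW,n+1)\longrightarrow H_P(\cT)\longrightarrow H^{n+1}_P(\cW_t,n+1).
\]
The morphism of mapping fibres $(id,P(\Phi))$ gives a commutative and $G_n$-equivariant square
\[
\begin{array}{ccc}
H^n(\cT,\Omega^{\leq n})&\longrightarrow&H_P(\cT)\\
\downarrow&&\downarrow\\
H^n_{dR}(W_t)&\overset{\mathbf i}{\longrightarrow}&H^{n+1}_P(\cW_t,n+1).
\end{array}
\]
Now $\epsilon H^*_{rig}(W_0/L)$ is concentrated in degree $n$, where the eigenvalues of $\Phi$ have absolute value $|\kappa|^{n/2}$. The roots of $P$ have absolute value $|\kappa|^{(n+1)/2}$. So $P(\Phi)$ is invertible on this space, and the upper arrow is an isomorphism on $\epsilon$-parts. Let $c\in\epsilon H^n(\cT,\Omega^{\leq n})$ correspond to $\epsilon(\widetilde\omega|_\cT)$. The class $c$ is independent of $t$, and the square shows that it restricts to $\varrho(t)$ on every $W_t$.

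Let $\varrho_D$ be the image of $c$ in the relative de Rham cohomology of $\cT$ over $D$. To differentiate it, use the morphism of exact sequences
\[
\begin{array}{ccccccccc}
0&\to&\Omega^{n+1}_\cT[-n-1]&\to&\Omega^\bullet_\cT&\to&\Omega^{\leq n}&\to&0\\
&&\downarrow&&\|&&\downarrow\\
0&\to&\pi^*\Omega^1_D\otimes\Omega^\bullet_{\cT/D}[-1]&\to&\Omega^\bullet_\cT&\to&\Omega^\bullet_{\cT/D}&\to&0.
\end{array}
\]
The connecting map of the first row sends $c$ to $\pm\epsilon\omega=\pm\omega$. That of the second row is the Gauss-Manin connection \cite{KO}. $\square$

\bigskip

Lemma \ref{formula} sees only one component of the primitive. The next lemma, a form of Bol's identity, shows that this component determines the others.

\begin{lemma}\label{bol}
Let $U$ be a disc in $Y^{rig}$ on which the Hodge bundle has a generator $\eta_U$. Let $\lambda$ be an analytic section of $\cL$ on $U$ such that $\nabla\lambda\in\Fil^n\cL\otimes\Omega^1_U$ and $\langle\lambda,\eta_U^n\rangle=0$. Then $\lambda=0$.
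\end{lemma}

\textbf{Proof:} The second hypothesis says that $\lambda\in\Fil^1\cL$. The Kodaira-Spencer map is an isomorphism on $Y$, so $\nabla$ induces isomorphisms $gr^j\cL\approx gr^{j-1}\cL\otimes\Omega^1_U$ for $1\leq j\leq n$. For such $j$, if $\lambda\in\Fil^j$, then the first hypothesis forces $\lambda\in\Fil^{j+1}$. Hence $\lambda\in\Fil^{n+1}\cL=0$. $\square$

\subsection{Translates by isogenies}

For $r\geq1$, let $H_r$ be the curve over $K$ which classifies the triples $(u,N,t)$, where $u\in Y$, $N\subset\cE_u$ is a cyclic subgroup of order $p^r$, and $t\in S^\circ$ lies over the point of $Y$ defined by $\cE_u/N$. The morphism $u:H_r\to Y$ is finite, and it is \'etale outside a finite subset $\Sigma$ of $Y$. There is a universal isogeny $\varphi:\cE_u\to\cE_t$ over $H_r$. Pulling back $\omega$ by $t$ and by $\varphi$, we obtain an algebraic section
\[
\vartheta=\varphi^*t^*\omega\quad\text{of}\quad u^*\Fil^n\cL\otimes\Omega^1_{H_r}.
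\]

\begin{lemma}\label{cusp}
Fix $e\geq0$. For all sufficiently large $r$, the following holds. Let $H'$ be a smooth connected curve over $\Qpb$, with two nonconstant morphisms $f_i=(u,N_i,t_i):H'\to H_r$, $i=1,2$, having the same first component. If $N_1\cap N_2$ has order $p^e$, then $f_1^*\vartheta\neq f_2^*\vartheta$.
\end{lemma}

\textbf{Proof:} Near each of the finitely many points $c\in S\setminus S^\circ$, the curve $\cE$ is a Tate curve with parameter $q_c$, and
\[
\omega=g_c\,\omega_{can}^n\otimes\frac{dq_c}{q_c}
\]
for a nonzero Laurent series $g_c$. After transport to $\mathbb C$, the form $\omega$ is square integrable, and the volume of the fibres for $\omega_{can}^n$ is bounded below near $c$. So $g_c$ vanishes at $c$, and the rational number $m_c=ord_c(g_c)/ord_c(q_c)$ is positive.

The modular curve of pairs $(u,N)$ is geometrically irreducible, so $(u,N_1)$ maps $H'$ dominantly to it. Hence $H'$ has a point, with values in the field of Puiseux series in $q$, at which $\cE_u=\mathrm{Tate}(q)$ and $N_1=\mu_{p^r}$. At this point $N_2\cap\mu_{p^r}=\mu_{p^e}$. Therefore $\cE_{t_i}=\mathrm{Tate}(q_i)$, with
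\[
q_1=q^{p^r},\qquad q_2^{\,p^{r-e}}=q^{p^e}.
\]
Let $c_i$ be the cusp to which $t_i$ specializes. Both isogenies multiply $\omega_{can}$ by nonzero constants, and $dq_i/q_i$ is a nonzero constant multiple of $dq/q$. So the coefficients of $f_1^*\vartheta$ and $f_2^*\vartheta$ with respect to $\omega_{can}^n\otimes dq/q$ have $q$-adic orders $m_{c_1}p^r$ and $m_{c_2}p^{2e-r}$. These differ as soon as $p^{2(r-e)}$ exceeds all the ratios $m_c/m_{c'}$. $\square$

\section{\textbf{Isogeny classes and infinite rank}}

We keep the assumptions of subsection \ref{setting}. Let $\overline A$ be the reduction of $\mathcal A$. We add the condition
\begin{equation}\label{extra}
\mathrm{rank}\ \mathrm{End}(\overline A_{\overline{\mathbb F}_p})>\mathrm{rank}\ \mathrm{End}(A_{\Qpb}).
\end{equation}
The extra endomorphisms move $A$ inside its residue disc without changing its isogeny class. This action is familiar from the work of Chai and of Hida on Hecke orbits.

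\begin{lemma}\label{orbit}
Assume that $A$ has a $K$-rational point of order $5$, defining $u_0\in Y(\cO_K)$, and that all endomorphisms of $\overline A$ are defined over the residue field of $K$. Let $\mathcal I$ be the set of those $u\in Y(\cO_K)$, in the residue disc of $u_0$, for which there is a $K$-isogeny $\beta_u:A\to\cE_u$ of degree prime to $p$. Then $\mathcal I$ has no isolated point.
\end{lemma}

\textbf{Proof:} Let $u\in\mathcal I$. By (\ref{extra}), there is an endomorphism $\alpha$ of $\overline A$ which does not lie in $\mathrm{End}(\cE_u)\otimes\Q$. For $m\geq1$, the isogeny $\alpha_m=1+p^m\alpha$ has degree prime to $p$, so it induces an automorphism of $\overline A[p^\infty]$. Use this automorphism to change the identification of the special fibre of $\cE_u[p^\infty]$ with $\overline A[p^\infty]$. By the Serre-Tate theorem (\cite{Katz}, theorem 1.2.1), we obtain a point $u_m\in Y(\cO_K)$ in the same disc, such that $\alpha_m$ lifts to an isogeny $\cE_u\to\cE_{u_m}$. Thus $u_m\in\mathcal I$. Also $u_m\neq u$, because $\alpha_m$ does not lift to an endomorphism of $\cE_u$.

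Given $l$, the endomorphism $p^m\alpha$ lifts to $\cE_u$ modulo $p^l$ for all large $m$ (\cite{Katz}, lemma 1.1.3). Then $\alpha_m$ lifts to an automorphism of $\cE_u[p^\infty]$ modulo $p^l$, so that $u_m\equiv u$ modulo $p^l$. Hence $u_m\to u$. $\square$

\begin{proposition}\label{padic}
Under (\ref{extra}), the numbers $I(\varphi)$ span an infinite-dimensional $\Q_p$-subspace of $\Qpb$.
\end{proposition}

\textbf{Proof:} Suppose they do not. Enlarge $K$ so that it contains all the $I(\varphi)$ and satisfies the hypotheses of lemma \ref{orbit}.

The Tate module $T_pA$ has Hodge-Tate weights $0$ and $1$, so some $\sigma\in\mathrm{Gal}(\Qpb/K)$ does not act on it as a scalar. Choose a direct summand $\Lambda\subset T_pA$ of rank one with $\sigma\Lambda\neq\Lambda$, and let $p^e$ be the index of $\Lambda+\sigma\Lambda$. Fix $r>e$ for which lemma \ref{cusp} holds.

The set $\mathcal I$ is infinite, so it contains a point $u_1\notin\Sigma$. Let $N=\beta_{u_1}(\Lambda/p^r\Lambda)$, and choose a point $(u_1,N,t)$ of $H_r$, defined over a finite Galois extension $L$ of $K$. Its conjugate under $\sigma$ is $(u_1,\sigma N,\sigma t)$, and $N\cap\sigma N$ has order $p^e$.

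Since $H_r\to Y$ is \'etale over $u_1$, our point extends to an analytic section $s_1:U_L\to H_r$, where $U$ is a small closed disc over $K$ centred at $u_1$. Let $s_2$ be the conjugate of $s_1$ under $\sigma$. Then
\begin{equation}\label{conj}
s_2(u)=\sigma(s_1(u))\qquad\text{for all }u\in U(K).
\end{equation}
Each $s_i$ gives a map $t_i:U_L\to S^\circ$ and a family of isogenies $\varphi_{i,u}:\cE_u\to\cE_{t_i(u)}$. Shrink $U$ so that $t_i$ takes values in a single residue disc $D_i$, and so that the Hodge bundle has a generator $\eta_U$ defined over $K$. By proposition \ref{primitive}, the analytic sections $\lambda_i=\varphi_i^*t_i^*\varrho_{D_i}$ of $\cL$ on $U_L$ satisfy
\[
\nabla\lambda_i=\pm s_i^*\vartheta ,
\]
with the same sign for $i=1,2$.

Let $u\in\mathcal I\cap U$, and write $\beta_u^*\eta_U=c_u\eta$ with $c_u\in K^*$. Lemma \ref{formula} gives
\[
I(\varphi_{i,u}\circ\beta_u)=\pm\left(\frac{\deg\beta_u}{c_u}\right)^n\langle\lambda_i,\eta_U^n\rangle(u).
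\]
By (\ref{conj}), the isogeny for $i=2$ is the conjugate under $\sigma$ of the one for $i=1$. Since the values of $I$ lie in $K$, formula (\ref{galois}) shows that the two left hand sides are equal. So the analytic function $\langle\lambda_1-\lambda_2,\eta_U^n\rangle$ vanishes on $\mathcal I\cap U$. This set is infinite by lemma \ref{orbit}, and $U$ is a closed disc, so the function is zero.

Lemma \ref{bol} now gives $\lambda_1=\lambda_2$, and hence $s_1^*\vartheta=s_2^*\vartheta$. Consider the part of $H_r\times_YH_r$ lying over $Y\setminus\Sigma$, and let $H'$ be its geometric connected component through $(s_1(u_1),s_2(u_1))$. The two pullbacks of $\vartheta$ to $H'$ are algebraic and agree on a disc, so they are equal. The order of $N_1\cap N_2$ is constant on $H'$, with value $p^e$. This contradicts lemma \ref{cusp}. $\square$

\bigskip

\textbf{Proof of theorem \ref{isog}:} Put $\omega=\Gamma^*\Omega$, $X=V\times A^n$ and $Z_\varphi=(\Gamma\times id)_*\Delta_\varphi$. Choose a finitely generated subring $R\subset k$ over which all the data are defined. We may assume that $V$, $A$ and $W\to S\to X_1(5)$ have smooth projective models over $R$, the last one being $\cE^n$ over the preimage of $Y$.

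By Noether normalization, $R[1/m]$ is finite over a polynomial ring over $\mathbb Z[1/m]$, for some $m$. For $p\nmid m$, send the variables to algebraically independent elements of $\mathbb Z_p$. This extends to an embedding of $R$ into the ring of integers of a finite extension $K$ of $\Q_p$. Choose such a prime $p>5$, inert in the field of complex multiplication of $A$ if there is one. Then (\ref{extra}) holds: the rank on its left hand side is always at least $2$, and it is $4$ in the case of complex multiplication.

Extend the embedding to the algebraic closure $k_0\subseteq k$ of the fraction field of $R$. Every pair $(t,\varphi)$ over $\Qpb$ is already defined over $k_0$. By compatibility with correspondences,
\begin{equation}\label{final}
AJ_p(Z_\varphi)(\Omega\otimes\eta^n)=I(\varphi).
\end{equation}
By proposition \ref{padic}, there is an infinite sequence of isogenies $\varphi_j$ for which the $I(\varphi_j)$ are linearly independent over $\Q_p$.

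Suppose that a finite rational combination $\sum a_jZ_{\varphi_j}$ lies in $\mathcal N(X)$. This relation holds over a countable algebraically closed field between $k_0$ and $k$. That field embeds into $\Qpb$ over $k_0$, because $\Qpb$ has uncountable transcendence degree. Lemma \ref{kills} and (\ref{final}) then give $\sum a_jI(\varphi_j)=0$, so all the $a_j$ vanish. $\square$

\bigskip

\textbf{Proof of theorem \ref{main}:} Part a) follows from theorems \ref{isog} and \ref{corr}, with $n=2$ and $V=E^3$.

For part b), take $A=E$. Then $\Omega\otimes\eta^2$ is a form of top degree on $E^5$, so it is fixed by $\epsilon_5$. Therefore (\ref{final}) also holds for $\epsilon_5Z_\varphi$, and the preceding argument shows that the cycles $\epsilon_5Z_{\varphi_j}$ are linearly independent in $\Gr(E^5)$. $\square$

\bigskip

We finish with the arithmetic scope of the result. Let $E$ be defined over a number field $F$, without complex multiplication. The proof applies to all sufficiently large $p$, and the functional (\ref{final}) factors through the \'etale Abel-Jacobi map. So the classes of our cycles span an infinite-dimensional $\Q_p$-subspace of
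\[
\varinjlim_{F'/F}H^1\left(F',\Sym^5H^1_{et}(E_{\overline\Q},\Q_p)(3)\right).
\]
We do not prove the equality between rank and order of vanishing over a fixed number field. Concerning higher powers, theorem \ref{isog} reduces the case of $\Sym^{2n+1}h^1(E)$ to an analogue of theorem \ref{corr} for $E^{n+1}$. We do not know whether such a correspondence exists for $n\geq3$.

\end{document}
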